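\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title[Biased isoperimetric stability in the whole range]{Stability for the Biased Edge Isoperimetric Inequality in the Whole Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\le 1/2$, and let $f$ be a Boolean function with $pI^p[f]\le \mu_p(f)(\log_p\mu_p(f)+\epsilon)$. Ellis, Keller and Lifshitz showed that $f$ is close to a subcube when $\epsilon\ln(1/p)$ is below a small constant. We prove stability theorems that hold for every $\epsilon$, with constants independent of $p$.

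For each $\alpha>0$, we find a subcube of measure at least $p^{O_\alpha(\epsilon)}\mu_p(f)$ on which $f$ has density at least $p^{\alpha\epsilon}$. For monotone increasing $f$, the density improves to $e^{-\alpha\epsilon}$. This proves, in a strong form, the conjecture of Kahn and Kalai that a monotone function with $pI^p[f]=O(\mu_p(f)\log(1/\mu_p(f)))$ has a density increment on a subcube of codimension $O(\log(1/\mu_p(f)))$.

We also bound the distance from $f$ to a union of $N$ subcubes. The case $N=1$ is the theorem of Ellis, Keller and Lifshitz, and the case $p=1/2$ is a theorem of Keller and Lifshitz.
\end{abstract}

\maketitle

\section{Introduction}

A stability theorem for an isoperimetric inequality describes the sets whose boundary is not much larger than the inequality requires. In the discrete cube with a biased measure, such descriptions have been available mainly for sets that are extremely close to optimal, and for sets of constant measure. This paper treats sets of any measure, at any distance from optimality.

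\subsection{The biased edge isoperimetric inequality and its stability}

Let $\mu_p$ be the product measure on $\{0,1\}^n$ in which each coordinate equals $1$ with probability $p$. For $f:\{0,1\}^n\to\{0,1\}$, write $\mu_p(f)$ for its expectation, and put
\[
I_j^p[f]=\Pr_{x\sim\mu_p}[f(x)\ne f(x\oplus e_j)],\qquad I^p[f]=\sum_j I_j^p[f].
\]
We always assume $f\not\equiv0$. A \emph{subcube} is obtained by fixing some coordinates, and it is \emph{increasing} if they are all fixed to $1$. We write $\mu_p(f\mid S)$ for the conditional expectation of $f$ on a subcube $S$.

\begin{thm}[see \cite{KK,EKL}]\label{thm:iso}
If $p\le1/2$, or if $f$ is monotone increasing, then $pI^p[f]\ge\mu_p(f)\log_p\mu_p(f)$.
\end{thm}

Increasing subcubes give equality. We say that $f$ has \emph{excess at most $\epsilon$} if
\[
pI^p[f]\le\mu_p(f)\left(\log_p\mu_p(f)+\epsilon\right),
\]
and we write $\epsilon'=\epsilon\ln(1/p)$. Extending a theorem of Ellis \cite{Ellis} for $p=1/2$, Ellis, Keller and Lifshitz proved the following.

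\begin{thm}[\cite{EKL}]\label{thm:EKL}
For each $\eta\in(0,1/2]$ there are $c_0,C>0$ with the following property. Suppose that $p\le1/2$, or that $p\le1-\eta$ and $f$ is monotone increasing. If $f$ has excess at most $\epsilon$ and $\epsilon'\le c_0$, then some subcube $S$, increasing if $f$ is, satisfies
$\mu_p(f\Delta1_S)\le C\frac{\epsilon'}{\ln(1/\epsilon')}\mu_p(f)$.
\end{thm}

\subsection{Larger excess, and a conjecture of Kahn and Kalai}

For $p=1/2$, Keller and Lifshitz \cite{KeLi} showed that a function of excess at most $\epsilon$ is within $\delta\mu_p(f)$ of a union of $2^{2^{O(\epsilon/\delta)}}$ subcubes, and that a double exponential is needed. Keevash and Long \cite{KeLo} independently obtained this with $(\epsilon/\delta)^2$ in place of $\epsilon/\delta$. For much larger excess there is the following conjecture, which was motivated by the study of thresholds.

\begin{conj}[Kahn and Kalai {\cite[Conjecture 4.1(a)]{KK}}]\label{conj:KK}
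For every $B$ there are $C,\delta>0$ such that the following holds for all $p$. If $f$ is non-constant and monotone increasing, and
\begin{equation}\label{eq:KK}
pI^p[f]\le B\mu_p(f)\ln(1/\mu_p(f)),
\end{equation}
then $\mu_p(f\mid S)\ge(1+\delta)\mu_p(f)$ for some increasing subcube $S$ of codimension at most $C\ln(1/\mu_p(f))$.
\end{conj}

Ellis proposed that for $p=1/2$ monotonicity can be dropped if all subcubes are allowed (see \cite{Ellis,KeLo}). Part (b) of the conjecture in \cite{KK}, which asks for an approximation of $f$ by a union of subcubes of this codimension, was disproved in \cite{KeLi}.

When $\mu_p(f)$ is bounded away from $0$ and $1$, the structure of $f$ under \eqref{eq:KK} is well understood, through work of Friedgut and Bourgain \cite{Friedgut}, Hatami \cite{Hatami}, Liu and Meng \cite{LM}, and Filmus and Minzer \cite{FM}. For small $\mu_p(f)$, the strongest result we know of is due to Keevash, Lifshitz, Long and Minzer \cite{KLLM}. It says that if $p\le1/2$, $R\ge1$ and $pI^p[f]<R\mu_p(f)$, then $f$ has density at least $e^{-CR}$ on an increasing subcube of codimension at most $CR$, where $C$ is an absolute constant. Under \eqref{eq:KK} this density is $\mu_p(f)^{CB}$, which is an increment only when $B$ is small.

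\subsection{A single subcube, for arbitrary excess}

Our two main theorems place no restriction on $\epsilon$.

\begin{thm}\label{thm:gen}
For each $\alpha\in(0,1]$ there is $C=C(\alpha)$ with the following property. Let $0<p\le1/2$ and $\epsilon\ge0$, and let $f$ be a Boolean function of excess at most $\epsilon$. Then some subcube $S$ satisfies
\[
\mu_p(S)\ge p^{C\epsilon}\mu_p(f)\qquad\text{and}\qquad\mu_p(f\mid S)\ge p^{\alpha\epsilon}.
\]
\end{thm}

For monotone functions, the bound on the density does not deteriorate as $p\to0$.

\begin{thm}\label{thm:mon}
For each $\alpha\in(0,1]$ there is $C=\exp(O(\alpha^{-2}\ln(2/\alpha)))$ with the following property. Let $0<p\le1/2$ and $\epsilon\ge0$, and let $f$ be a monotone increasing Boolean function of excess at most $\epsilon$. Then some increasing subcube $S$ satisfies
\[
\operatorname{codim}(S)\le\log_p\mu_p(f)+C\epsilon\qquad\text{and}\qquad\mu_p(f\mid S)\ge e^{-\alpha\epsilon}.
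\]
\end{thm}

In particular, the density $e^{-CR}$ in \cite{KLLM} can be raised to $e^{-\alpha R}$ for monotone $f$, with codimension $O_\alpha(R)$. The freedom to take $\alpha$ small gives the following.

\begin{cor}\label{cor:KK}
Conjecture \ref{conj:KK} is true. Moreover, for $B\ge1$ and $\alpha\in(0,1]$ there is $C=C(B,\alpha)$ such that, for all $p\in(0,1)$, every monotone increasing $f$ satisfying \eqref{eq:KK} has
\[
\mu_p(f\mid S)\ge\mu_p(f)^{\alpha}
\]
for some increasing subcube $S$ of codimension at most $C\ln(1/\mu_p(f))$. For $p=1/2$ the same holds for arbitrary $f$, with $S$ not necessarily increasing.
\end{cor}

\subsection{Approximation by a union of subcubes}

The subcubes above may contain only a small part of $f$. Our last result accounts for almost all of it.

\begin{thm}\label{thm:union}
For each $\eta\in(0,1/2]$ there is $C=C(\eta)$ with the following property. Suppose that $p\le1/2$, or that $p\le1-\eta$ and $f$ is monotone increasing. Let $N$ be a positive integer, and let $f$ have excess at most $\epsilon$, where $0<\epsilon'<\log_2(N+1)$. Then some non-empty union $U$ of at most $N$ disjoint subcubes satisfies
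\[
\mu_p(f\Delta1_U)\le\frac{C\epsilon'}{\ln\left(\log_2(N+1)/\epsilon'\right)}\,\mu_p(f).
\]
If $N=1$ and $f$ is monotone increasing, then $U$ can be taken to be increasing.
\end{thm}

Taking $N=1$ recovers Theorem \ref{thm:EKL}. Taking $N=2^{2^{O(\epsilon'/\delta)}}$ gives error $\delta\mu_p(f)$, which extends the theorem of \cite{KeLi} from $p=1/2$ to all $p\le 1/2$.

\subsection{Organization of the paper}

Section \ref{sec:prelim} sets up notation and proves some lemmas on entropy and energy. Section \ref{sec:main} contains the proofs of Theorems \ref{thm:gen} and \ref{thm:mon} and of Corollary \ref{cor:KK}, and Section \ref{sec:sharp} discusses their sharpness. Theorem \ref{thm:union} is proved in Section \ref{sec:union}. Section \ref{sec:open} lists what remains open.

\section{Entropy, energy and sprinkling}\label{sec:prelim}

\subsection{Notation and terminology}

We write $\lambda=\ln(1/p)$ and $\mu=\mu_p(f)$, and identify points of a cube with sets of coordinates. Expectations are taken under $\mu_p$ unless stated otherwise. For a function $F$, the restriction $F_{J\to z}$ is a function of the coordinates outside $J$. We abbreviate it to $F_J$ when $z$ is the all-ones vector.

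A \emph{density} is a function $F\ge0$ with $\E F=1$, and its entropy is $D(F)=\E[F\ln F]$. Jensen's inequality gives
\begin{equation}\label{eq:gibbs}
\E[F\ln h]\le D(F)\qquad\text{whenever }h\ge0\text{ and }\E h\le1 .
\end{equation}
In particular, the support of $F$ has measure at least $e^{-D(F)}$.

In the spirit of \cite{KLLM,KLM}, we call $h\ge0$ \emph{$r$-global} if $\E[h_J]\le r^{|J|}$ for all $J$, including $J=\emptyset$. For a density $F$, let
\[
\theta(F)=\max_{J\ne\emptyset}\frac{\ln\E[F_J]}{|J|}\in[-\infty,\lambda],
\]
and call a maximising set \emph{extremal}. Suppose $\theta=\theta(F)>0$, $J$ is extremal and $j\in J$. Then $\E[F_{J\setminus\{j\}}]\le e^{-\theta}\E[F_J]$, so
\begin{equation}\label{eq:extremal}
\E\left[(F_{J\setminus\{j\}})_{j\to0}\right]\le\frac{e^{-\theta}-p}{1-p}\,\E[F_J].
\end{equation}

Finally, put $d(q)=q\ln\frac qp+(1-q)\ln\frac{1-q}{1-p}$, and recall that $0\le d(q)\le\frac{(q-p)^2}{p(1-p)}$.

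\begin{lem}\label{lem:two}
Let $q\in[0,1]$, and suppose that $p\le1/2$ or $q\ge p$. Put $\beta=|q-p|/(1-p)$. Let $(\pi,\pi_0)=(1-q,1-p)$ if $q\ge p$, and $(\pi,\pi_0)=(q,p)$ otherwise. Then
\[
\text{\rm(i)}\quad\lambda\beta-d(q)\ge\pi\ln(\pi_0/\pi),\qquad\qquad\text{\rm(ii)}\quad d(q)\le\beta\ln(1+2\beta/p).
\]
\end{lem}

\begin{proof}
The difference of the two sides of (i) is $\lambda\beta-(1-\pi)\ln\frac{1-\pi}{1-\pi_0}$. This is concave in $\pi\in[0,\pi_0]$ and vanishes at $\pi_0$. At $\pi=0$ it equals $0$ in the first case. In the second case it equals $\frac{p\lambda}{1-p}-\ln\frac1{1-p}$, which is non-negative for $p\le1/2$ \cite[Claim 2.2]{EKL}.

For (ii), if $p\le q<1$ then
\[
d(q)=\beta\ln\tfrac qp+(1-\beta)\left(p\ln\tfrac qp+(1-p)\ln\tfrac{1-q}{1-p}\right)\le\beta\ln\tfrac qp\le\beta\ln(1+\beta/p),
\]
and $q=1$ follows by continuity. If $q<p$, then $y=(1-p)\beta/p\le1$, and $d(q)\le\beta y\le\beta\ln(1+2y)$.
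\end{proof}

\subsection{An energy which penalises gradual change}

From here until the end of Section \ref{sub:gen} we assume $p\le1/2$. Fix $M\ge3$ and put $\kappa=1-1/M$. For $a\ge b\ge0$, define the following variant of the Huber loss:
\[
\chi(a,b)=\begin{cases}M(a-b)^2&\text{if }b\ge\kappa a,\\ a^2-b^2/\kappa&\text{if }b<\kappa a.\end{cases}
\]
For $a>0$ we have
\begin{equation}\label{eq:chi}
\frac{(a^2-b^2)^2}{a^2}\le\frac{4\chi}M\ \text{ if }\kappa a\le b\le a,\qquad
\frac{a^2}M\le\chi\le a^2-b^2\le2\chi\ \text{ if }b<\kappa a.
\end{equation}
We use two extensions to $a<b$: the \emph{symmetric} one, $\chi(a,b)=\chi(b,a)$, and the \emph{one-sided} one, $\chi(a,b)=2(a-b)^2$. Both are $C^1$ and homogeneous of degree $2$.

With $t=b/a$, write $\partial_a\chi=2a\phi(t)$ and $\partial_b\chi=2b\psi(t)$. For $t\le1$,
\[
\phi(t)=\min\{1,M(1-t)\},\qquad\psi(t)=-\min\{1/\kappa,M(1/t-1)\}.
\]
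For $t>1$, the pair $(\phi(t),\psi(t))$ equals $(\psi(1/t),\phi(1/t))$ in the symmetric case and $(2-2t,2-2/t)$ in the one-sided case. In both cases $\psi$ is non-decreasing, and $\phi$ is non-increasing and $M$-Lipschitz. Differentiating in $y$ and using homogeneity, we see that
\begin{equation}\label{eq:convex}
\chi(\sqrt y,\sqrt z)\text{ is convex in }(y,z),\qquad\chi(\sqrt y,\sqrt z)+2M\sqrt{yz}\text{ is concave in }(y,z).
\end{equation}

For $F\ge0$, put $\chi_j=\chi(\sqrt{F_{j\to1}},\sqrt{F_{j\to0}})$ and define the \emph{energy}
\[
\cH(F)=p\sum_j\E\chi_j .
\]
Then $\cH(f/\mu)=pI^p[f]/\mu$ for every $M$, provided $\chi$ is symmetric or $f$ is monotone increasing. Let $t_j=\sqrt{F_{j\to0}/F_{j\to1}}$, and on the support of $F$ define
\[
w_j(x)=\phi(t_j)\ \text{ if }x_j=1,\qquad w_j(x)=\tfrac p{1-p}\psi(t_j)\ \text{ if }x_j=0 .
\]
For $F(x)>0$, the derivative of $\cH$ with respect to $F(x)$ is $\mu_p(x)\sum_jw_j(x)$. Euler's identity gives $\E[Fw_j]=p\E\chi_j$. For $G\ge0$, we also write
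\[
\cE_G(u)=p\sum_k\E\left[G_{k\to0}(u_{k\to1}-u_{k\to0})^2\right].
\]
The next lemma plays the role of the classical ground-state transformation.

\begin{lem}\label{lem:restrict}
Let $G=F_{J\to z}$, and let $u\ge0$ be a function of the coordinates outside $J$. Suppose that $u$ is constant, or $F$ is monotone increasing, or $\chi$ is symmetric. Then, with each $w_k$ restricted in the same way as $F$,
\[
\cH(u^2G)\le\E\Big[u^2G\sum_{k\notin J}w_k\Big]+4M\cE_G(u).
\]
\end{lem}

\begin{proof}
Working edge by edge, it suffices to show for numbers $u,v\ge0$ that
\[
\chi(ua,vb)\le u^2a^2\phi(b/a)+v^2b^2\psi(b/a)+4Mb^2(u-v)^2,
\]
where a term with a zero coefficient is read as $0$. If $u=v$, this is Euler's identity. In the other two cases we may assume $a\ge b$, by monotonicity or by symmetry, and also $a>0$.

If $b\ge a/4$, bound the concave function in \eqref{eq:convex} by its tangent plane at $(a^2,b^2)$. This gives the inequality with last term $Mab(u-v)^2\le4Mb^2(u-v)^2$.

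If $b<a/4$, the first two terms on the right sum to $u^2a^2-v^2b^2/\kappa$. This equals $\chi(ua,vb)$ unless $vb>\kappa ua$. In that event $u\le3v/8$ and $\chi(ua,vb)\le u^2a^2+2v^2b^2$, so the difference is at most $\frac72v^2b^2\le9b^2(u-v)^2$.
\end{proof}

\subsection{Sprinkling}

For a coordinate $j$ and $z\in\{0,1\}$, let
\[
E_{j,z}=\{F_{j\to1-z}<\kappa^2F_{j\to z}\}.
\]
This is the analogue of the event that $j$ is pivotal. We call a density $F$ \emph{$\sigma$-expanding} if for all $j,z$ and all $u\ge0$, writing $G=F_{j\to z}$, we have
\[
\E[u^2G1_{E_{j,z}}]\le\sigma\left(\cE_G(u)+\E[u^2G]\right).
\]
Every density is $1$-expanding.

Let $X\sim\mu_p$ and $0\le s\le(1-p)/p$. Form $W_s\supset X$ by adding each missing element independently with probability $q_s=sp/(1-p)$. Then $W_s\sim\mu_{p(1+s)}$, and given $W_s$, each of its elements lies in $X$ independently with probability $1/(1+s)$. Put
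\[
F^{[s]}(w)=\E[F(X)\mid W_s=w],\qquad\cD(s)=\E\left[F^{[s]}(W_s)\ln F^{[s]}(W_s)\right].
\]
The function $\cD$ is continuous, $\cD(0)=D(F)$, and $\cD((1-p)/p)=0$.

\begin{lem}\label{lem:sprinkle}
Let $F$ be a $\sigma$-expanding density and let $0<s<(1-p)/p$. If $F$ is monotone increasing, then
\[
-\cD'(s)\le\left(8/M+4\min\{1,\sigma+\sigma/s\}\right)\cH(F).
\]
If $F$ is arbitrary and $\chi$ is symmetric, the same holds with the right-hand side multiplied by $3+4\ln(1+1/s)$.
\end{lem}

\begin{proof}
As $s$ grows, each missing element enters $W_s$ at rate $p/(1-p-ps)$, whatever the law of $X$. Differentiating therefore gives
\[
-\cD'(s)=p\sum_j\E\,\Theta\big(F^{[s]}_{j\to0},F^{[s]}_{j\to1}\big),\qquad\Theta(y,y')=y\ln\frac y{y'}-y+y'\le\frac{(y'-y)^2}{y'},
\]
where the expectation is over $W_s$.

Fix $j$, write $W=W_s\setminus\{j\}$, and let $y_z=\E[F_{j\to z}\mid W]$. The two arguments of $\Theta$ are $y_0$ and $y'=(y_1+sy_0)/(1+s)$. There are three cases.
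\begin{itemize}
\item If $y_1\ge y_0$, then $\Theta\le(y_1-y_0)^2/y_1$.
\item If $y_1<y_0$ and $y'\ge y_0/2$, then $\Theta\le2(y_0-y_1)^2/y_0$.
\item Otherwise $y_1<y_0/2$, and $\Theta\le y_0\ln(1+1/s)\le4\ln(1+1/s)(y_0-y_1)^2/y_0$.
\end{itemize}
Only the first case occurs for monotone $F$. Fix $z$, with $z=1$ in the monotone case, and put $G=F_{j\to z}$, $\Delta=(G-F_{j\to1-z})_+$ and $E=E_{j,z}$. It suffices to prove that
\begin{equation}\label{eq:goal}
\E\left[\frac{\E[\Delta\mid W]^2}{\E[G\mid W]}\right]\le\left(8/M+4\min\{1,\sigma+\sigma/s\}\right)\E\chi_j ,
\end{equation}
where $0/0=0$. Split $\Delta=\Delta1_{E^c}+\Delta1_E$, at the cost of a factor $2$. By the Cauchy--Schwarz inequality and \eqref{eq:chi}, the first part contributes at most $2\E[1_{E^c}\Delta^2/G]\le8\E\chi_j/M$.

For the second part, put $v(W)=\E[\Delta1_E\mid W]/\E[G\mid W]\in[0,1]$ and $u(x)=\E[v(W)\mid X=x]$. Its contribution is $2m$, where
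\[
m=\E[Gv(W)^2]=\E[\Delta1_Eu]\le\E[\Delta1_E].
\]
Jensen's inequality gives $\E[Gu^2]\le m$. Given $X=x$ and $k\notin x$, the difference $u(x\cup\{k\})-u(x)$ is $1/q_s$ times the covariance of $v(W)$ with $1_{\{k\in W\}}$. By Bessel's inequality,
\[
\sum_{k\notin x}\big(u(x\cup\{k\})-u(x)\big)^2\le\frac1{q_s}\E[v(W)^2\mid X=x].
\]
Multiplying by $\frac p{1-p}G(x)$ and averaging gives $\cE_G(u)\le m/s$. Hence
\[
m^2\le\E[\Delta1_E]\,\E[u^2G1_E]\le\E[\Delta1_E]\,\sigma(1+1/s)\,m .
\]
Since $\E[\Delta1_E]\le2\E\chi_j$ by \eqref{eq:chi}, we obtain \eqref{eq:goal}.
\end{proof}

When $p$ is small we cannot afford to sprinkle all the way, and we use global hypercontractivity instead. Let $T_\rho$ be the noise operator which keeps each coordinate with probability $\rho$ and otherwise resamples it. Let $\partial_J$ be the composition of the maps $g\mapsto g_{j\to1}-g_{j\to0}$ over $j\in J$.

\begin{thm}[{\cite[Theorem 1.3]{KLLM}}]\label{thm:hyp}
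For $p\le1/2$ and $g:\{0,1\}^n\to\mathbb R$, we have $\|T_{1/5}g\|_4^4\le\|g\|_2^2\max_{J\subset[n]}\|\partial_Jg\|_2^2$.
\end{thm}

\begin{lem}\label{lem:global}
If $F$ is a $100$-global density, then $D(F)\le44\left(\cD(0)-\cD(1/2)\right)$.
\end{lem}

\begin{proof}
Let $g=\sqrt F$. If $z\in\{0,1\}^J$ has $i$ ones, then $\|g_{J\to z}\|_2^2\le100^i2^{|J|-i}$. So $\|\partial_Jg\|_2\le(10+\sqrt2)^{|J|}\le12^{|J|}$. As $\partial_JT_\rho=\rho^{|J|}T_\rho\partial_J$, Theorem \ref{thm:hyp} applied to $T_{1/12}g$ shows that $\|T_\rho g\|_4\le1$ for $0\le\rho\le1/60$.

Consider the Markov chain $X_0,Y_1,X_1,\dots,Y_{11},X_{11}$ in which $X_0\sim\mu_p$, the set $Y_i$ is obtained from $X_{i-1}$ by sprinkling with $s=1/2$, and $X_i$ keeps each element of $Y_i$ with probability $2/3$. The step from $X_{i-1}$ to $X_i$ is $T_\rho$ with $\rho=\frac{2/3-p}{1-p}\in[0,2/3]$, and $(2/3)^{11}<1/60$. By H\"older's inequality, $h=g(X_0)g(X_{11})^{3/2}$ has expectation at most $1$.

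Now tilt the law of the chain by the density $F(X_0)\prod_{i=1}^{11}F(X_i)/F^{[1/2]}(Y_i)$. Under the new law each $X_i$ has density $F$, and each $Y_i$ has density $F^{[1/2]}$. Applying \eqref{eq:gibbs} on this space gives $\frac54D(F)\le D(F)+11(\cD(0)-\cD(1/2))$.
\end{proof}

\section{Proofs of the single-subcube theorems}\label{sec:main}

We look for a density $F$ of small entropy, supported on a restriction of $f$. The proof of Theorem \ref{thm:mon} has five steps.
\begin{enumerate}
\item We choose the restriction and $F$ together, minimising the energy minus a reward for entropy, with a small charge for each fixed coordinate.
\item Fixing more coordinates does not help, so $F$ is global in a strong sense.
\item A maximum principle shows that $F$ is monotone increasing.
\item By steps (2) and (3), the pivotal events are rare. Concentrating $F$ on one of them would earn a large reward, so it must cost a lot of energy. This says that $F$ is expanding.
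\item By the lemmas on sprinkling, the entropy of $F$ is then much smaller than its energy.
\end{enumerate}
The principle that rare pivotal events are sensitive to noise goes back to Kahn, Kalai and Linial \cite{KKL}, and it drives the arguments of \cite{KLLM}. The minimisation makes it available relative to $F$, however small $\mu$ may be. Minimisers of energy minus entropy are a classical tool for logarithmic Sobolev inequalities; see Rothaus \cite{Rothaus}.

Throughout this section we write $k=\log_p\mu$.

\subsection{The minimisation problem}

Let $f$ be as in Theorem \ref{thm:mon}, and let $\chi$ be one-sided. The parameters $M\ge3$ and $0<\gamma<\min\{1/200,1/M\}$ will be chosen in Section \ref{sub:finish}. Put
\[
\theta_1=\tfrac12\ln2,\qquad c_2=\tfrac1{24},\qquad c_1=(1-\gamma-c_2\theta_1)/\lambda .
\]
Consider triples $(J,F,h)$, where $J\subset[n]$, $F$ is a density on $\{0,1\}^{[n]\setminus J}$ supported on $\{f_J=1\}$, and $h$ is a $\sqrt2$-global function on the same cube. Define
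\[
\Phi(J,F,h)=\cH(F)-c_1D(F)-c_2\E[F\ln h]+\gamma|J| .
\]
This is lower semicontinuous on a compact set. Among its minimisers, choose $(J_0,F,h)$ with $|J_0|$ as large as possible.

Since $\mu_p(f_J)\le\min\{1,p^{k-|J|}\}$, the function $2^{k/2}f$ is $\sqrt2$-global. Comparison with $(\emptyset,f/\mu,2^{k/2}f)$ gives
\begin{equation}\label{eq:start}
\Phi(J_0,F,h)\le\epsilon+\gamma k .
\end{equation}
Varying $F$ on its support shows that, on this support,
\begin{equation}\label{eq:EL}
\sum_jw_j-c_1\ln F-c_2\ln h=\Lambda
\end{equation}
for a constant $\Lambda$. Averaging against $F$ shows that $\Lambda=\Phi(J_0,F,h)-\gamma|J_0|$.

Let $J\subset[n]\setminus J_0$ be non-empty and let $G=F_J$. Let $u\ge0$ have $Z=\E[u^2G]>0$, put $F'=u^2G/Z$, and let $h'$ be $\sqrt2$-global. Then $(J_0\cup J,F',h')$ has strictly larger $\Phi$ than our minimiser. If $u$ is constant or $F$ is monotone increasing, Lemma \ref{lem:restrict} and \eqref{eq:EL} turn this into
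\begin{equation}\label{eq:compare}
\E\Big[F'\Big(\sum_{j\in J}w_j+c_1\ln\frac{F'}G+c_2\ln\frac{h'}{h_J}\Big)\Big]<\gamma|J|+\frac{4M\cE_G(u)}Z .
\end{equation}

\subsection{The minimiser is global}

Let $\xi(\theta)=\frac{1-e^{-\theta}}{1-p}-\frac\theta\lambda$. This function is concave and vanishes at $0$ and at $\lambda$. On $[0,2\theta_1]\subset[0,\lambda]$ we have $\xi''\le-1/2$, so
\begin{equation}\label{eq:xi}
\xi(\theta_1)\ge\theta_1^2/4\ge\theta_1/12 .
\end{equation}

\begin{claim}\label{cl:global}
We have $\theta(F)\le24\gamma$, and we may assume that $h=F$.
\end{claim}

\begin{proof}
Write $\theta=\theta(F)$. If $\theta\le\theta_1$, then $F$ is $\sqrt2$-global, and we replace $h$ by $F$. By \eqref{eq:gibbs} the triple is still a minimiser. As $24\gamma<\theta_1$, it remains to bound $\theta$, and we may assume $\theta>0$.

Let $J$ be extremal. The function $h'=e^{-\min\{\theta,\theta_1\}|J|}h_J$ is $\sqrt2$-global. Apply \eqref{eq:compare} with this $h'$ and with $u=1$. Since $\phi(t)\ge1-t^2$ for all $t\ge0$, \eqref{eq:extremal} gives $\E[F'w_j]\ge\frac{1-e^{-\theta}}{1-p}$ for each $j\in J$. Therefore
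\[
\frac{1-e^{-\theta}}{1-p}<\gamma+c_1\theta+c_2\min\{\theta,\theta_1\}.
\]
If $\theta\ge\theta_1$, this says that $\xi(\theta)<(\gamma+c_2\theta_1)(1-\theta/\lambda)$. That is impossible, because $\gamma+c_2\theta_1\le\theta_1/12$, while \eqref{eq:xi} and concavity give $\xi(\theta)\ge\frac{\theta_1}{12}(1-\theta/\lambda)$. So $\theta<\theta_1$, and then $\theta/12\le\xi(\theta)<\gamma+\theta/24$.
\end{proof}

From now on $h=F$. Put $c=c_1+c_2$. By \eqref{eq:xi} we have $\frac1{1-p}-\frac1\lambda=\xi'(0)\ge\frac1{12}$, and so $\frac1{24}\le c<\frac1{1-p}$.

\subsection{The minimiser is monotone}

\begin{claim}\label{cl:mono}
$F$ is monotone increasing.
\end{claim}

\begin{proof}
Consider pairs $x$ and $y=x\cup\{j\}$ with $j\notin x$ and $F(x)>0$. As $f$ is monotone, $f_{J_0}(y)=1$.

Suppose first that $F(y)=0$. Replace $F$ by the normalisation of $F+\delta^21_{\{y\}}$, and $h$ by $(F+\delta^21_{\{y\}})/(1+\delta^2)$, which is $\sqrt2$-global. As $\delta\to0$, the contribution of the edge $xy$ to the energy decreases by $\Omega(\delta)$. Every other term of $\Phi$ increases by at most $O(\delta^2\ln(1/\delta))$. This contradicts minimality, so $F(y)>0$ for all such pairs.

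Now choose the pair maximising $t=\sqrt{F(x)/F(y)}$, and suppose that $t>1$. For $i\ne j$, maximality gives $F(x\oplus e_i)/F(x)\le F(y\oplus e_i)/F(y)$. Since $x_i=y_i$, the monotonicity of $\phi$ and $\psi$ implies $w_i(x)\ge w_i(y)$. Subtracting \eqref{eq:EL} at $y$ from \eqref{eq:EL} at $x$, we get
\[
2c\ln t\ge w_j(x)-w_j(y)=\frac2{1-p}\Big(p\big(1-\tfrac1t\big)+(1-p)(t-1)\Big)\ge\frac{2\ln t}{1-p}.
\]
For the last step, note that the bracket is affine in $p$ and is at least $\ln t$ at $p=0$ and at $p=1/2$. This contradicts $c<1/(1-p)$.
\end{proof}

\subsection{The minimiser is expanding}

\begin{claim}\label{cl:exp}
$F$ is $\sigma$-expanding, where $\sigma=96M/\ln(1/(M\gamma))$.
\end{claim}

\begin{proof}
Fix $j$. By Claim \ref{cl:mono}, $E_{j,0}$ is empty. Put $E=E_{j,1}$, $G=F_{j\to1}$ and $\Delta=G-F_{j\to0}\ge0$. Let $J$ be a set of $i$ coordinates other than $j$. Claim \ref{cl:global} gives $\E[G_J]\le e^{24\gamma(i+1)}$, and monotonicity gives $\E[F_J]\ge1$. Hence
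\[
\E[\Delta_J]=\frac{\E[G_J]-\E[F_J]}{1-p}\le48\gamma(i+1)e^{24\gamma(i+1)} .
\]
Since $24\gamma\le0.12$ and $49(i+1)e^{0.12(i+1)}\le120\cdot2^{i/2}$ for all $i\ge0$, the function $h'=(G+\Delta/\gamma)/120$ is $\sqrt2$-global. On $E$ we have $\Delta\ge G/M$, so
\[
\ln(h'/G)\ge1_E\ln(1/(M\gamma))-\ln120 .
\]
Apply \eqref{eq:compare} to the set $\{j\}$. Here $w_j\ge0$, and $\E[F'\ln F']\ge\E[F'\ln h']$ by \eqref{eq:gibbs}. So $c\,\E[u^2G\ln(h'/G)]\le\gamma Z+4M\cE_G(u)$. As $c\ge1/24$, we conclude that
\[
\ln(1/(M\gamma))\,\E[u^2G1_E]\le(\ln120+24\gamma)\E[u^2G]+96M\cE_G(u).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:mon}}\label{sub:finish}

If $\sigma\le1/4$, the three claims together with Lemmas \ref{lem:sprinkle} and \ref{lem:global} give
\[
D(F)\le44\,\cH(F)\int_0^{1/2}\Big(\frac8M+4\min\Big\{1,\frac{2\sigma}s\Big\}\Big)ds\le44\Big(\frac4M+8\sigma\ln\frac1\sigma\Big)\cH(F).
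\]
Choose $M=O(1/\alpha)$ and $\sigma=\Omega(\alpha/\ln(2/\alpha))$ so that the right-hand side is at most $\alpha\cH(F)/4$. This corresponds to $1/\gamma=Me^{96M/\sigma}=\exp(O(\alpha^{-2}\ln(2/\alpha)))$.

Let $S$ be the increasing subcube with fixed set $J_0$. Then $\mu_p(f\mid S)\ge e^{-D(F)}$. As $\mu\ge p^{|J_0|}\mu_p(f\mid S)$, we have $k\le|J_0|+D(F)/\lambda$. Now \eqref{eq:start} reads
\[
\big(\cH(F)-(c+\gamma/\lambda)D(F)\big)+\gamma\big(|J_0|+D(F)/\lambda-k\big)\le\epsilon .
\]
The second bracket is non-negative. The first is at least $\cH(F)/2$, because $c+\gamma/\lambda\le2$. Hence $\cH(F)\le2\epsilon$, so $D(F)\le\alpha\epsilon$, and also $|J_0|\le k+\epsilon/\gamma$. \qed

\subsection{Proof of Theorem \ref{thm:gen}}\label{sub:gen}

Let $\chi$ be symmetric, and let $M\ge3$ and $0<\gamma\le1/2$. Minimise
\[
\cH(F)-\frac{1-\gamma}\lambda D(F)+\gamma\log_p\mu_p(S)
\]
over subcubes $S$ and densities $F$ on $S$ supported on $\{f=1\}$. Take a minimiser for which $S$ has the largest codimension. Comparison with the whole cube and $f/\mu$ gives
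\[
\big(\cH(F)-D(F)/\lambda\big)+\gamma\big(\log_p\mu_p(S)+D(F)/\lambda-k\big)\le\epsilon,
\]
and as before the second bracket is non-negative. It is therefore enough to show, with $1/\gamma$ bounded in terms of $\alpha$, that
\begin{equation}\label{eq:enough}
D(F)\le\alpha\lambda\cH(F)/2 .
\end{equation}
Indeed, we then have $\cH(F)\le2\epsilon$, $D(F)\le\alpha\lambda\epsilon$ and $\log_p\mu_p(S)\le k+\epsilon/\gamma$.

The derivation of \eqref{eq:compare} now applies to every restriction $G=F_{J\to z}$ with $J\ne\emptyset$, and to every $u\ge0$ with $Z>0$. It gives
\begin{equation}\label{eq:compare2}
\E\Big[F'\Big(\sum_{j\in J}w_j+\frac{1-\gamma}\lambda\ln\frac{F'}G\Big)\Big]<\gamma\log_p\mu_p(z)+\frac{4M\cE_G(u)}Z .
\end{equation}
Note that $w_j\ge-3/2$ in the symmetric case.

\medskip\noindent\emph{Case (a): $p$ is small in terms of $\alpha$.}
Take $M=3$ and $\gamma=1/2$, so that $\phi(t)\ge1-6t^2$. If $\theta=\theta(F)>0$, apply \eqref{eq:compare2} with $J$ extremal, $z$ all ones and $u=1$. By \eqref{eq:extremal}, we obtain
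\[
24(e^{-\theta}-e^{-\lambda})-(1-\theta/\lambda)>0 .
\]
The left-hand side is convex in $\theta$ and vanishes at $\lambda$. When $\lambda\ge7$ it is negative at $\ln100$, so $F$ is $100$-global. Lemma \ref{lem:global} and Lemma \ref{lem:sprinkle} with $\sigma=1$ give $D(F)\le C_0\cH(F)$ for an absolute constant $C_0$. This proves \eqref{eq:enough} for $p\le p_0:=\exp(-\max\{7,2C_0/\alpha\})$.

\medskip\noindent\emph{Case (b): $p_0<p\le1/2$.}
We take $M\ge30$ large and then $\gamma$ small, depending only on $\alpha$. Fix $j$, and put $e_j^*=p\E\chi_j$. We first show that $e_j^*\le2\gamma$.

Let $q=p\E[F_{j\to1}]$, and let $H(q)$ be its binary entropy in natural units. Apply \eqref{eq:compare2} with $J=\{j\}$ and $u=1$, and average over $z=1,0$ with weights $q,1-q$. This gives
\begin{equation}\label{eq:query}
\lambda e_j^*<d(q)+\gamma H(q).
\end{equation}
Let $m\le1\le m'$ be the two numbers $\E[F_{j\to z}]$. In the notation of Lemma \ref{lem:two}, $\beta=p(m'-m)$ and $\pi=\pi_0m$. By \eqref{eq:convex}, $e_j^*\ge p\chi(\sqrt{m'},\sqrt m)$.

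If $\sqrt{m/m'}\ge29/30$, then the definition of $\chi$ and \eqref{eq:chi} give $e_j^*\ge15p(\sqrt{m'}-\sqrt m)^2$. Also $d(q)\le p(m'-m)^2\le5p(\sqrt{m'}-\sqrt m)^2$. So $d(q)\le\lambda e_j^*/2$, and \eqref{eq:query} yields $e_j^*\le2\gamma$.

Otherwise $1\ge m+p(m'-m)\ge(1+p/15)m$, so $\ln(1/m)\ge p/30$. Moreover $e_j^*\ge\beta-pm/(M-1)$. For large $M$, Lemma \ref{lem:two}(i) gives
\[
\lambda e_j^*-d(q)\ge pm\Big(\ln\frac1m-\frac\lambda{M-1}\Big)\ge\frac p2\,m\ln\frac1m .
\]
But $H(q)=H(\pi)\le m(1+\ln(1/m))\le(1+30/p)\,m\ln(1/m)$, which contradicts \eqref{eq:query} for small $\gamma$. Thus $e_j^*\le2\gamma$.

Now let $G=F_{j\to z}$. The function $h'=\frac p3(G+\chi_j/\gamma)$ has $\E h'\le1$, and $\chi_j\ge G/M$ on $E_{j,z}$. By \eqref{eq:gibbs},
\[
\E[F'\ln(F'/G)]\ge\ln(1/(M\gamma))\,\E[F'1_{E_{j,z}}]-\ln(3/p).
\]
So \eqref{eq:compare2} shows that $F$ is $\sigma$-expanding with $\sigma=O_{p_0}(M/\ln(1/(M\gamma)))$. Integrating Lemma \ref{lem:sprinkle} over its whole range, we get
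\[
D(F)\le\cH(F)\int_0^{1/p_0}\big(3+4\ln(1+1/s)\big)\big(8/M+4\min\{1,\sigma+\sigma/s\}\big)\,ds .
\]
The integral tends to $0$ as $M\to\infty$ and $\sigma\to0$. This proves \eqref{eq:enough}. \qed

\subsection{The deduction of Corollary \ref{cor:KK}}

Let $p\le1/2$ and put $\epsilon=B\ln(1/\mu)$. By \eqref{eq:KK}, $f$ has excess at most $\epsilon$, and Theorem \ref{thm:iso} gives $k\le\epsilon$. Theorem \ref{thm:mon}, with $\alpha/B$ in place of $\alpha$, provides the required subcube. For $p=1/2$ and arbitrary $f$, use Theorem \ref{thm:gen} instead.

If $p>1/2$, let $m=\lceil\log_2\frac1{1-p}\rceil$, and define $p'\le1/2$ by $(1-p')^m=1-p$. Form $f'$ by replacing each variable of $f$ with the OR of $m$ new variables. Then $\mu_{p'}(f')=\mu$. Since $m(1-p)\le m2^{1-m}\le1$, we have
\[
p'I^{p'}[f']=\tfrac{p'}{1-p'}\,m(1-p)I^p[f]\le2pI^p[f].
\]
So $f'$ satisfies \eqref{eq:KK} with $2B$ in place of $B$. An increasing subcube for $f'$ yields one for $f$ with the same density and no larger codimension.

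It remains to obtain the increment in Conjecture \ref{conj:KK}. Apply Theorem \ref{thm:iso} with bias $1-p$ to the dual function $1-f(\bar x)$. Since $(1-p)\ln\frac1{1-p}\le p$, this gives $pI^p[f]\ge(1-\mu)\ln\frac1{1-\mu}$. As $\mu\ln(1/\mu)\le1-\mu$, \eqref{eq:KK} forces $\mu\le1-e^{-B}$. Taking $\alpha=1/2$, we get $\mu_p(f\mid S)\ge\mu^{1/2}\ge(1+e^{-B}/2)\mu$. \qed

\section{Sharpness of Theorems \ref{thm:gen} and \ref{thm:mon}}\label{sec:sharp}

In both theorems, $C(\alpha)$ must be at least exponential in $1/\alpha$. To see this we use the dual tribes function, as in \cite{KK,KeLi}. Let $p=1/2$, and let $f$ be the AND of $m$ ORs on disjoint sets of $w$ variables. Put $\epsilon=pI^p[f]/\mu=mw/(2^w-1)$. Then $f$ has excess at most $\epsilon$, and $\log_p\mu\le\epsilon$.

For $\alpha=1/(4w)$ we have $\alpha\epsilon\le2^{-w}m/2$. Each OR with no fixed coordinate contributes a factor $1-2^{-w}$ to the density. A subcube on which $f$ has density at least $e^{-\alpha\epsilon}$ must therefore have codimension at least $m/2$. Hence $1+C(\alpha)\ge(2^w-1)/(2w)$. As $m$ is arbitrary, the example also shows that the codimension must be allowed to grow linearly in $\epsilon$.

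Next, the density $p^{\alpha\epsilon}$ in Theorem \ref{thm:gen} cannot be replaced by $e^{-\alpha\epsilon}$. Take $\lfloor p^{-2}\rfloor$ disjoint pairs of variables, and let $f=1$ when no pair equals $(1,1)$. The excess is at most $3$, and $\mu\to1/e$ as $p\to0$. To raise the density by any fixed factor, one must fix a coordinate in $\Omega(p^{-2})$ of the pairs, and the resulting subcube has measure $e^{-\Omega(1/p)}$. The same example shows that Corollary \ref{cor:KK} needs monotonicity when $p$ is small.

\section{Unions of subcubes -- Proof of Theorem \ref{thm:union}}\label{sec:union}

We follow the scheme of \cite{KeLi,KeLo}: find an influential coordinate, split on it, and discard a half if it is very light. The main task is to find the coordinate with bounds independent of $p$. For this we adapt the idea of Keevash and Long of bounding the mutual information between two blocks of coordinates. All constants in this section may depend on $\eta$.

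\subsection{A chain rule for the excess}

Let $\nu$ be $\mu_p$ conditioned on $\{f=1\}$. Define
\[
r_j=pI_j^p[f]/\mu,\quad R=\sum_jr_j,\quad L=\ln(1/\mu),\quad K=\lambda R-L,
\]
so that $0\le K\le\epsilon'$. Let $q_j=\nu(x_j=1)$ and $\omega_j=\lambda r_j-d(q_j)$. The quantity $\beta_j=|q_j-p|/(1-p)$ is at most $r_j$. So Lemma \ref{lem:two}, applied to $q_j$, gives
\begin{equation}\label{eq:omega}
\omega_j\ge\lambda(r_j-\beta_j)+\pi\ln(\pi_0/\pi)\ge0,\qquad\omega_j\ge r_j\ln\frac1{p+2\beta_j}.
\end{equation}
Conditioning on $x_j$ lowers $R$ by $r_j$ and $L$ by $d(q_j)$, on average under $\nu$. Hence, as in \cite{EKL},
\begin{equation}\label{eq:chain}
K(f)=\omega_j+q_jK(f_{j\to1})+(1-q_j)K(f_{j\to0}).
\end{equation}
We write $D(\cdot\|\cdot)$ for relative entropy, and use the standard bound
\begin{equation}\label{eq:event}
\nu_1(A)\ln(1/\nu_2(A))\le D(\nu_1\|\nu_2)+\ln2\qquad\text{for every event }A .
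\end{equation}
Primes will indicate quantities attached to a restriction $f'$ of $f$.

\begin{lem}\label{lem:half}
There are a partition $[n]=T\cup V$ and a non-zero restriction $f'=f_{T\to y}$ such that
\[
L'\ge L/2-1,\qquad\sum_{j\in V}\omega'_j\le8K,\qquad D(\nu'\|\nu_V)\le8K,
\]
where $\nu_V$ is the marginal of $\nu$ on $V$.
\end{lem}

\begin{proof}
Choose $T$ uniformly at random, take $X\sim\nu$ independently, and let $y=X_T$. Put
\[
\iota=\ln\frac{\nu(X)}{\nu_T(X_T)\nu_V(X_V)}=L(f_{T\to X_T})+L(f_{V\to X_V})-L .
\]
The expected values of $R$ for these two restrictions sum to $R(f)$. By Theorem \ref{thm:iso}, it follows that $\E D(\nu'\|\nu_V)=\E\iota\le K$. Also $\E e^{-\iota}\le1$, so $\iota\ge-2$ with probability at least $1-e^{-2}$. By the symmetry between $T$ and $V$, we have $L'\ge L/2-1$ with probability greater than $0.4$.

Let $\Omega_j(s)$ be the expected value of $\omega_j$ after $X$ is revealed on an $s$-random subset of $[n]\setminus\{j\}$. As coordinates are revealed, $r_j$ and $q_j$ evolve as martingales. Since $d$ is convex, $\Omega_j$ is non-increasing. Revealing all coordinates in a random order and using \eqref{eq:chain}, we get
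\[
K=\sum_j\int_0^1\Omega_j(s)\,ds\ge\frac12\sum_j\Omega_j(1/2)=\E\sum_{j\in V}\omega'_j .
\]
By Markov's inequality, each of the last two conditions fails with probability at most $1/8$.
\end{proof}

\subsection{There is an influential coordinate}

We use Talagrand's inequality \cite[Theorem 1.5]{Tal}. For a Boolean function $f$ and any $p$, it gives, with $C$ absolute,
\begin{equation}\label{eq:tal}
\mu(1-\mu)\le C\ln\frac2{p(1-p)}\sum_j\frac{p(1-p)I_j^p[f]}{\ln\left(1/(p(1-p)I_j^p[f])\right)} .
\end{equation}

\begin{lem}\label{lem:infl}
There are $c,\tau_0>0$ such that if $\max_jr_j\le\tau\le\tau_0$, then $K\ge c(1-\mu)\ln(1/\tau)$.
\end{lem}

\begin{proof}
Put $\ell=\ln(1/\tau)$, and suppose that $K<c(1-\mu)\ell$. Below, implied constants do not depend on $c$ or $\tau_0$, both of which we take small. By \eqref{eq:tal}, $K+L=\lambda R=\Omega((1-\mu)\ell)$. Hence $L+1\ge L/(1-\mu)=\Omega(\ell)$. Take $f'$ from Lemma \ref{lem:half}, so that $L'=\Omega(\ell)$.

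We shall find an event $A$, depending on at most $\tau^{-1/2}$ coordinates of $V$, such that
\begin{equation}\label{eq:A}
\nu'(A)\ge1/6,\qquad\mu_p(A)\le e^{-\Omega(\ell)} .
\end{equation}
This suffices. Resampling the coordinate $j$ moves $\nu$ by at most $r_j$ in total variation, so $\nu(A)\le\mu_p(A)+\tau^{1/2}=e^{-\Omega(\ell)}$. Then \eqref{eq:event} gives $8K+\ln2=\Omega(\ell)$, a contradiction.

Let $Q=\{j\in V:\beta'_j\ge\tau^{1/8}\}$.

\medskip\noindent\emph{Case (a): $|Q|>\tau^{-1/2}$.}
Let $\nu^*$ be the product measure with the same marginals as $\nu'$. Then
\[
D(\nu'\|\nu^*)=L'-\sum_jd(q'_j)\le\sum_j\omega'_j\le8K .
\]
Choose $\lfloor\tau^{-1/2}\rfloor$ elements of $Q$, and let $Y$ be the average of $\operatorname{sgn}(q'_j-p)(x_j-p)$ over them. Its mean is $0$ under $\mu_p$, and at least $\eta\tau^{1/8}$ under $\nu^*$. Let $A=\{Y\ge\eta\tau^{1/8}/2\}$. By Hoeffding's inequality, $\mu_p(A)$ and $\nu^*(A^c)$ are both at most $\tau$. By \eqref{eq:event}, $\nu'(A^c)\le(8K+\ln2)/\ell\le1/2$. So \eqref{eq:A} holds.

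\medskip\noindent\emph{Case (b): $|Q|\le\tau^{-1/2}$.}
For $j\in V\setminus Q$, \eqref{eq:omega} gives $\omega'_j=\Omega(r'_j\min\{\lambda,\ell\})$. On the other hand, the Poincar\'e inequality and Theorem \ref{thm:iso} give
\[
R'\ge\max\{1-\mu',L'/\lambda\}=\Omega(\ell/\min\{\lambda,\ell\}).
\]
Since $\sum_j\omega_j'\le8c\ell$, it follows that $\sum_{j\notin Q}r'_j\le R'/2$. Hence
\[
\sum_{j\in Q}d(q'_j)\ge\lambda R'/2-8K\ge L'/3 .
\]
Let $\varphi$ be the density of the marginal of $\nu'$ on $Q$. Then $\ln\varphi\le L'$, and $\E_{\nu'}\ln\varphi\ge\sum_{j\in Q}d(q_j')\ge L'/3$. So $A=\{\ln\varphi\ge L'/6\}$ has $\nu'(A)\ge1/6$ and $\mu_p(A)\le e^{-L'/6}$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:union}}

Define $\tau<1$ by $\tau^{-10}=\log_2(N+1)/\epsilon'$, and put $\ell=\ln(1/\tau)$. We must achieve error $O(\epsilon'/\ell)\mu$. A single point of $\{f=1\}$, taken to be the top point if $f$ is monotone, is a subcube with error less than $\mu$. Since $\epsilon'\ge\tau^{10}$, this deals with $\tau$ bounded away from $0$. It also lets us replace an empty $U$ by a non-empty one. So we may assume that $\tau$ is small.

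We grow a decision tree whose nodes are non-zero restrictions of $f$. A node with all $r_j\le\tau$ is \emph{terminal}. At any other node, choose $j$ with $r_j>\tau$.
\begin{itemize}
\item If $\omega_j\ge\tau^4$, the node is \emph{branching}, and we continue with both children.
\item If $\omega_j<\tau^4$, we discard the child whose conditional probability is $\pi$, in the notation of Lemma \ref{lem:two}. For monotone $f$, this is the child $x_j=0$.
\end{itemize}
In the second case, \eqref{eq:omega} gives $\beta_j\ge\tau/2$, so $\pi_0-\pi\ge\eta\tau/2$. It also gives $\pi(\pi_0-\pi)\le\pi\ln(\pi_0/\pi)<\tau^4$. Therefore $\pi\le\tau\pi_0$, and so $\pi\le\omega_j/\ell$.

Let $m=\lceil\tau^{-5}\rceil-1$. When a path reaches its $(m+1)$th branching node, we stop and discard that node. There are then at most $2^m$ terminal nodes. Let $U$ be the union of the terminal subcubes on which $f$ has density at least $1/2$.

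Follow the path of $X\sim\nu$. By \eqref{eq:chain}, the sum of the $\omega_j$ over the queried coordinates, plus the value of $K$ at the last node, has expectation $K(f)$. We bound three contributions to $\mu_p(f\Delta1_U)/\mu$.
\begin{itemize}
\item Discarded children contribute at most $K/\ell$.
\item Discarded branching nodes contribute at most $K/((m+1)\tau^4)\le K\tau$.
\item A terminal node $f'$ contributes at most $2(1-\mu')$ times the probability of reaching it. By Lemma \ref{lem:infl}, these terms sum to $O(K/\ell)$.
\end{itemize}
The total is $O(\epsilon'/\ell)$.

It remains to count the subcubes. If $\epsilon'>\tau^5$, then $m<\tau^{-5}<\log_2(N+1)$, so $2^m\le N$. If $\epsilon'\le\tau^5$, which is always the case when $N=1$, then there is no branching node. Indeed, the first one would be reached with probability at least $1-K/\ell\ge1/2$, giving $K\ge\tau^4/2>\tau^5$. So there is only one terminal subcube, and it is increasing if $f$ is. \qed

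\section{Open Problems}\label{sec:open}

We have not determined the best constant in Theorem \ref{thm:mon}. Our bounds place it between $\exp(\Omega(1/\alpha))$ and $\exp(O(\alpha^{-2}\ln(2/\alpha)))$. The optimal width bound of Filmus and Minzer \cite{FM}, for functions of constant measure, suggests that the lower bound is the truth. In our proof, the extra factor $1/\alpha$ comes from the weight $M$ in Claim \ref{cl:exp}.

Corollary \ref{cor:KK} produces one subcube on which $f$ is dense. It would be interesting to know whether, for every $\delta>0$, the increasing subcubes of codimension $O_{B,\alpha,\delta}(\ln(1/\mu))$ on which $f$ has density at least $\mu^\alpha$ must cover all but a $\delta$-fraction of $f$. This would be a natural substitute for part (b) of the conjecture of Kahn and Kalai.

\end{document}
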